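\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks,linkcolor=blue,citecolor=green!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtcolorbox{modelbox}[1]{colback=black!4,colframe=black!70,fonttitle=\bfseries,title={#1}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
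\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\pp}{\mathsf p}
\newcommand{\He}{\mathrm{He}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}{\operatorname{av}}

\title{Gaussian equivalence when the features are trained:\\
A universal surrogate for non-convex empirical risk minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian equivalence predicts the errors of a high-dimensional learning problem by replacing its features with Gaussian ones of the same covariance. Wen, Hu, Lu, Fan and Misiakiewicz showed that this prediction can be wrong already for random features. They corrected it, for convex problems at quadratic sample size, by conditioning on the signal. We determine what takes its place when the problem is not convex and the features are themselves trained.

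Our main theorem covers every noise-stable class of predictors on latent Gaussian data whose entropy is at most proportional to the sample size. Up to any prescribed accuracy, such a class has the same optimal training errors and the same test errors as a \emph{Gaussian multi-index model} whose number of indices does not depend on the dimension. We assume no convexity, no relation between sample size and dimension, and no central limit theorem. For smooth deep networks without influential neurons, ordinary Gaussian equivalence holds at the global minimum.

We then solve the surrogate for a two-layer network with trained hidden weights, width $m\asymp d$ and $n\asymp d^2$ samples. Under an explicit stability condition, valid at every noise level once $n/(md)$ is large enough, the training error, test error and neuron overlaps of the global minimizer are given by a one-dimensional minimization.
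\end{abstract}

\tableofcontents

\section{Introduction}

The exact theory of high-dimensional estimation is mostly a theory of Gaussian designs. Comparison inequalities, message passing and the Kac--Rice formula give the errors of many estimators when the covariates are Gaussian \cite{TOH15,VDGK25,AMS25}. Learning methods, however, are built from nonlinear functions of the data. A universality principle is needed to connect the two.

Consider empirical risk minimization (ERM) over predictors $(f_\theta)_{\theta\in\Theta}$ with a penalty $r$:
\begin{equation}\label{eq:erm}
\hR^*=\inf_{\theta\in\Theta}\big\{\hR(\theta)+r(\theta)\big\},\qquad
\hR(\theta)=\frac1n\sum_{i=1}^n\ell\big(y_i,f_\theta(x_i)\big).
\end{equation}
\emph{Gaussian equivalence theory} (GET) asserts that the errors do not change if the process $\theta\mapsto f_\theta(x)$, together with the signal behind the label, is replaced by a Gaussian process with the same mean and covariance. This is a theorem for random features in the proportional regime \cite{HL23}. It is also a theorem for models with finitely many linear indices, if a central limit theorem is assumed in every admissible direction \cite{MS22}. For wide networks with trained weights it serves as an unproved ansatz \cite{MU25,BCN25}.

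Wen, Hu, Lu, Fan and Misiakiewicz \cite{WHL25} showed that GET fails for random features when $n\asymp d^2$. Their Conditional Gaussian Equivalent (CGE) model keeps the few non-Gaussian features that depend on the signal directions and makes the rest Gaussian. In their setting the features are frozen and the objective is convex, and the non-Gaussian directions can be read off from the label. A trained network has none of these properties. We therefore ask: \emph{which Gaussian model describes a general ERM problem, and can it be solved when the features are learned?}

\subsection{An example: a spike that is not in the labels}\label{sec:example}

Let $x\sim\mathcal N(0,I_d)$, and let $f_A(x)=(x^\top Ax-\operatorname{Tr}A)/\sqrt2$ for symmetric $A$ with $\|A\|_F=1$. Take a constant label and the loss $\ell(t)=(t+1/\sqrt2)_-$. There is no signal to condition on, so CGE and GET coincide. In both, every prediction is $\mathcal N(0,1)$. Symmetrization and contraction bound the expected optimal training error from below by
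\[
\E\,(G+1/\sqrt2)_--Cd/\sqrt n,\qquad G\sim\mathcal N(0,1),
\]
which is positive when $n/d^2$ is a large constant. The true optimal training error is zero for every $n$, because $A=uu^\top$ gives $f_A\ge-1/\sqrt2$ everywhere. The optimizer has created a non-Gaussian direction of its own.

No fixed subspace is responsible, so the correction has to depend on the parameter. Write $f_A=\sum_i\lambda_i\He_2(\la u_i,x\ra)$, with $\He_j$ the normalized Hermite polynomials. The terms with large $|\lambda_i|$ are functions of a few Gaussian projections of $x$. The terms with small $|\lambda_i|$ add up to one nearly Gaussian variable. Thus $f_A$ is a polynomial in a bounded number of nearly Gaussian \emph{indices}. We will show that every noise-stable predictor has this form, and that these indices can be made exactly Gaussian without changing the optimization problem.

\subsection{Summary of main results}

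\begin{enumerate}
\item[(1)] \emph{A universal surrogate} (Theorem~\ref{thm:main}, Corollary~\ref{cor:test}). Every noise-stable model of entropy $O(n)$ is equivalent, to any accuracy, to a \emph{Multi-index Gaussian Equivalent} (MGE) model with boundedly many indices. One surrogate serves for all penalties and constraints and for all losses in a Lipschitz class. The label can be any noise-stable function.

\item[(2)] \emph{Deep networks} (Theorem~\ref{thm:deep}). The theorem applies to spectrally bounded networks of any fixed depth that are described by $O(n)$ bits. If the activation is smooth and no hidden neuron has a macroscopic influence on the output, then GET itself holds for the global minimum.

\item[(3)] \emph{Exact asymptotics with learned features} (Theorem~\ref{thm:scm}). For the soft committee machine of width $m\asymp d$, with continuous weights and $n/(md)\to\alpha$, we compute the errors of the global least-squares minimizer. They are determined by
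\[
\min_{q\in[0,1]}\Big\{\sqrt{\Delta+2\kappa(1)-2\kappa(q)}-\sqrt{\kappa'(1)(1-q^2)/\alpha}\Big\}
\]
whenever the minimizer satisfies a stability condition. Here $\Delta$ is the noise variance and $\kappa$ is the nonlinear part of the kernel of the activation.
\end{enumerate}

To our knowledge, (1) is the first universality theorem for general nonlinear, non-convex ERM that does not assume Gaussian predictions. We also know of no earlier rigorous formula for the global minimizer of a network with non-quadratic activation, trained hidden weights and $n\asymp md\asymp d^2$.

Section~\ref{sec:model} defines the models and Section~\ref{sec:results} states the results. Section~\ref{sec:outline} outlines the proofs, which are given in full in the appendices.

\subsection{Additional related work}

\paragraph{Universality.} Interpolating a free energy one sample at a time, or along a path, is a standard method. Our use of it is closest to \cite{MS22,BM25}, where the predictions are Gaussian by assumption or by a constraint on the parameter. Non-Gaussian surrogates for convex problems that are linear in the parameter appear in \cite{WHL25,YLTL26,ZLTL26}. Related questions arise in ellipsoid fitting \cite{MW26,KS26}. The authors of \cite{WHL25} announce an extension of CGE to abstract chaos expansions, which we have not seen.

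\paragraph{Structure of Gaussian polynomials.} De and Servedio \cite{DS14} proved that a polynomial of Gaussian variables is close to a polynomial in boundedly many nearly Gaussian ones; see also \cite{Kan17}. Lemma~\ref{lem:reg} is a form of their decomposition, for which we give a short compactness proof. What is new here is its use across an exponentially large class, and the resulting statement about optimization.

\paragraph{Trained networks.} At extensive width, exact results exist for the quadratic activation, which reduces to matrix sensing \cite{XMZK25,ETZK25}. For other activations there are heuristic predictions in the Bayesian setting \cite{BCN25,NB26} and at widths $m\ll d$ \cite{PON25}. For non-convex models with a fixed number of indices, see \cite{VDGK25,MS26}. Matching Gordon's bound by an iterative construction under a stability condition is the strategy of \cite{VDGK25}. Our construction adapts ideas of Bolthausen \cite{Bol14}, Subag \cite{Sub21} and Montanari and Subag \cite{MSu23}.

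\section{The Multi-index Gaussian Equivalent model}\label{sec:model}

\subsection{Empirical risk minimization on latent Gaussian data}

All the randomness of one sample, including label noise, is carried by $x\sim\mathcal N(0,I_d)$. The label $y=y(x)$ and the predictors $f_\theta(x)$ are square-integrable, and
\[
v_\theta=(y,f_\theta)
\]
takes values in $\R^k$. We let $n\to\infty$. The integer $k$ is fixed, while $d$, $\Theta$, $y$, $f_\theta$ and $r$ may depend on $n$ in any way. The penalty $r:\Theta\to[0,\infty]$ is deterministic and not identically $\infty$; infinite values encode constraints. The training objective is \eqref{eq:erm}, and the test error is
\[
\cR(\theta)=\E\,\ell_{\rm test}(v_\theta(x)).
\]
We write $\|\cdot\|$ for the $L^2$ norm and $|\cdot|$ for the Euclidean norm.

\subsection{The Gaussian Equivalent model}

Let $\cH_j$ be the $j$-th Wiener chaos, spanned by the multivariate Hermite polynomials of degree $j$. For $f\in L^2$, define $\xi(f)$ by expanding $f$ in the orthonormal Hermite basis and replacing each non-constant basis element by its own independent standard Gaussian. The process $\xi$ is linear, Gaussian, and has the same means and covariances as $f\mapsto f(x)$. Each sample receives an independent copy $\xi_i$.

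\begin{modelbox}{Gaussian Equivalent (GE) model}
\[
y^{\sG}=\xi(y),\qquad f^{\sG}_\theta=\xi(f_\theta).
\]
\end{modelbox}

If the observed label is a Lipschitz function of a latent signal, we let $y$ be that signal and absorb the link function into the loss.

\subsection{The Multi-index Gaussian Equivalent model}

An \emph{index} of degree $j\ge1$ is an element $g\in\cH_j$ with $\|g\|=1$. It is \emph{$t$-regular} if $\E g^4\le3+t$. This is the genericity condition that \cite{WHL25} imposes on the target. Every linear index is $0$-regular.

\begin{definition}\label{def:rep}
A \emph{representation of size $K$} consists of indices $g_1,\dots,g_K$ of degree at most $K$, and a polynomial map $\Phi$ on $\R^K$ of degree at most $K$ with coefficients in $[-K,K]$. Given $\eta>0$ and $\omega:\mathbb N\to(0,\infty)$, it is \emph{$(\eta,\omega)$-admissible for $v$} if
\[
\|v-\Phi(g_1,\dots,g_K)\|\le\eta\quad\text{and every $g_i$ is $\omega(K)$-regular.}
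\]
Its \emph{lift} is the random vector $\Phi(\xi(g_1),\dots,\xi(g_K))$.
\end{definition}

Let $\pi:\Theta\to\Theta$ be a discretization, that is, a map with finite range. For each $\theta\in\pi(\Theta)$, choose an $(\eta,\omega)$-admissible representation $(\Phi_\theta,g_{\theta,1},\dots,g_{\theta,K_\theta})$ of $v_\theta$. We require the label component of the lift to be the same for all $\theta$.

\begin{modelbox}{Multi-index Gaussian Equivalent (MGE) model}
\[
(y^{\sM},f^{\sM}_\theta)=\Phi_{\theta'}\big(\xi(g_{\theta',1}),\dots,\xi(g_{\theta',K_{\theta'}})\big),\qquad\theta'=\pi(\theta).
\]
\end{modelbox}

We call $\max_\theta K_\theta$ the \emph{size} of the model. Each $\xi(g)$ is an inner product between a coefficient vector and a standard Gaussian vector. A model of bounded size is therefore a multi-index model with exactly Gaussian covariates. Superscripts $\sG$ and $\sM$ denote errors computed in the two surrogates.

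\section{Main results}\label{sec:results}

\subsection{Assumptions}

Fix $\pp\in\{1,2\}$ and $\Lambda>0$.

\begin{assumption}[Loss]\label{a:loss}
Each of $\ell$ and $\ell_{\rm test}$ has the form $\varrho^{\pp}$, where $\varrho:\R^k\to[0,\infty)$ is $\Lambda$-Lipschitz and $\varrho(0)\le\Lambda$.
\end{assumption}

\begin{assumption}[Noise stability]\label{a:stab}
Let $P_{>D}$ be the projection onto $\bigoplus_{j>D}\cH_j$. Then
\[
\sup_{n,\theta}\|v_\theta\|<\infty\qquad\text{and}\qquad\lim_{D\to\infty}\sup_{n,\theta}\|P_{>D}v_\theta\|=0.
\]
\end{assumption}

\begin{assumption}[Entropy]\label{a:ent}
For every $\delta>0$ there is $C_\delta$ such that, for all large $n$, some $\pi=\pi_\delta:\Theta\to\Theta$ with at most $e^{C_\delta n}$ values satisfies $\sup_\theta\|f_\theta-f_{\pi(\theta)}\|\le\delta$ and
\[
\P\Big(\sup_\theta\frac1n\sum_{i=1}^n|f_\theta(x_i)-f_{\pi(\theta)}(x_i)|^{\pp}>\delta^{\pp}\Big)\le\delta.
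\]
\end{assumption}

The second part of Assumption~\ref{a:stab} holds for polynomials of bounded degree. It also holds for uniformly Lipschitz functions, since $\|P_{>D}f\|^2\le\E|\nabla f|^2/D$. In particular, the inputs may be produced from $x$ by a Lipschitz generative model.

Assumption~\ref{a:ent} is trivial if $|\Theta|\le e^{Cn}$. With $\pp=1$, it also holds for any $L^2$-bounded subset of a space of scalar functions of dimension at most $Cn$. Indeed, for a $\delta'$-net in $L^2$, symmetrization and contraction bound the expected supremum by $\delta'(1+4\sqrt C)$. This covers norm-bounded random feature models with polynomial activation in every scaling.

\subsection{Universality under the MGE model}

\begin{theorem}[Universal surrogate]\label{thm:main}
Under Assumptions~\ref{a:loss}--\ref{a:ent}, for every $\eps\in(0,1)$ there are $\delta,\eta>0$, a function $\omega$ and an integer $K$ with the following properties. They do not depend on $n$, $d$ or $r$, and they depend on the losses only through $\Lambda$ and $\pp$.
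\begin{itemize}
\item[(i)] For all large $n$ there is an $(\eta,\omega)$-admissible MGE model on $\pi_\delta$ of size at most $K$.
\item[(ii)] Every sequence of $(\eta,\omega)$-admissible MGE models on $\pi_\delta$ of bounded size satisfies, for every sequence of penalties,
\[
\limsup_{n\to\infty}\P\big(|\hR^*-\hR^{*,\sM}|>\eps\big)\le\eps,\qquad
\limsup_{n\to\infty}\ \sup_{\theta\in\Theta}|\cR(\theta)-\cR^{\sM}(\theta)|<\eps.
\]
\end{itemize}
The two data sets may be coupled arbitrarily.
\end{theorem}

Because the penalty is arbitrary, the theorem also locates the minimizers.

\begin{corollary}[Universality of test error]\label{cor:test}
In the setting of Theorem~\ref{thm:main}(ii), let $I$ be a deterministic interval. Suppose that, with probability tending to one, every $\theta$ with $\hR^{\sM}(\theta)+r(\theta)\le\hR^{*,\sM}+3\eps$ has $\cR^{\sM}(\theta)\in I$. Then, with probability at least $1-2\eps-o(1)$, every $\theta$ with $\hR(\theta)+r(\theta)<\hR^*+\eps$ has $\operatorname{dist}(\cR(\theta),I)\le\eps$.
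\end{corollary}

Now consider networks of depth $L$ and arbitrary widths,
\[
x^0=x,\qquad x^l=\sigma(W_lx^{l-1}+b_l)\quad(1\le l\le L),\qquad f_\theta(x)=\la a,x^L\ra+c.
\]

\begin{theorem}[Deep networks]\label{thm:deep}
Fix $L$ and $B$. Let $\sigma$ be $B$-Lipschitz, and let $\Theta$ be a set of at most $e^{Bn}$ networks with $\|W_l\|_{\op},|a|,|\E f_\theta|\le B$. Let Assumption~\ref{a:loss} hold.
\begin{itemize}
\item[(a)] Theorem~\ref{thm:main} applies for every label that satisfies Assumption~\ref{a:stab}.
\item[(b)] Suppose in addition that $\sigma\in C^2$, $|\sigma''|\le B$, and no neuron is influential:
\begin{equation}\label{eq:infl}
\sup_{\theta\in\Theta}\ \sum_{l=1}^L\sum_j\E\big(\partial f_\theta/\partial x^l_j\big)^4\longrightarrow0.
\end{equation}
Let each coordinate of $y$ be the sum of a linear function of bounded norm and a network satisfying the same conditions. Then, for every sequence of penalties,
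\[
\hR^*-\hR^{*,\sG}\overset{\P}{\longrightarrow}0,\qquad\sup_\theta|\cR(\theta)-\cR^{\sG}(\theta)|\longrightarrow0.
\]
\end{itemize}
\end{theorem}

The cardinality bound holds when there are $O(n)$ parameters, each stored with a bounded number of bits. Part (a) includes ReLU networks. For $L=1$, condition \eqref{eq:infl} says that $\sum_ja_j^4\to0$.

\subsection{Exact asymptotics for a trained network of extensive width}

Let $\sigma=\sum_j\mu_j\He_j$ be odd, nonlinear and $C^2$, with $\sigma'$ and $\sigma''$ bounded. For $W\in\R^{m\times d}$ with rows $w_j$, the \emph{soft committee machine} is
\[
f_W(x)=\frac1{\sqrt m}\sum_{j=1}^m\sigma(\la w_j,x\ra).
\]
We take $m/d\to\gamma\in(0,\infty)$ and $n/(md)\to\alpha\in(1,\infty)$. The labels are $y=f_{W^*}(x)+\sqrt\Delta\,z$, where $\Delta>0$ and $z$ is an additional standard Gaussian coordinate. The teacher $W^*$ is deterministic, with unit rows, $\|W^*\|_{\op}\le B_*$, and $|\la w_j^*,w_l^*\ra|\le d^{-2/5}$ for $j\ne l$. Independent uniform rows have these properties with high probability.

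Fix $B>2B_*+1+\sqrt\gamma$. We minimize $\hR(W)=\frac1n\sum_i(y_i-f_W(x_i))^2$ over
\[
\cW=\Big\{W:\ |w_j|=1\ \text{for all }j,\quad\|W\|_{\op}\le B,\quad\max_{j\ne l}|\la w_j,w_l\ra|\le d^{-1/3}\Big\}.
\]
The excess test error is $\cE(W)=\|f_W-f_{W^*}\|^2$. Define
\[
\kappa(t)=\sum_{j\ge3}\mu_j^2t^j,\qquad U(q)=\Delta+2\kappa(1)-2\kappa(q),\qquad
\cL(q)=\sqrt{U(q)}-\sqrt{\kappa'(1)(1-q^2)/\alpha}.
\]

\begin{theorem}[Global minimizer of the soft committee machine]\label{thm:scm}
Let $q_*$ minimize $\cL$ on $[0,1]$.
\begin{itemize}
\item[(a)] We always have $\min_{\cW}\hR^{1/2}\ge\cL(q_*)-o_\P(1)$.
\item[(b)] Suppose that
\begin{equation}\label{eq:R}
(1-q_*^2)\Big(\frac{\kappa'(1)}{U(q_*)}+\frac{\kappa''(1)}{\kappa'(1)}\Big)\le1.
\end{equation}
Then $\min_{\cW}\hR\to\cL(q_*)^2$ in probability. If moreover $q_*$ is the only minimizer, then every $\widehat W\in\cW$ with $\hR(\widehat W)\le\min_\cW\hR+o_\P(1)$ satisfies
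\[
\cE(\widehat W)\overset{\P}{\longrightarrow}2\kappa(1)-2\kappa(q_*),\qquad
\min_{\varsigma}\frac1m\sum_{j}\big|\la\widehat w_j,w^*_{\varsigma(j)}\ra-q_*\big|\overset{\P}{\longrightarrow}0,
\]
where $\varsigma$ ranges over permutations of the neurons.
\item[(c)] For every $\sigma$ and $\Delta$, the minimizer is unique and satisfies \eqref{eq:R} once $\alpha$ is large enough.
\end{itemize}
\end{theorem}

\subsection{Discussion}\label{sec:disc}

\paragraph{Relation to the CGE model.} Suppose that the predictors are polynomials of degree at most $D$ and $n\asymp d^D$. By Lemma~\ref{lem:reg}, their representations can be taken linear in the indices of degree $D$. The remaining indices have only $O(d^{D-1})=o(n)$ coefficients. The surrogate is then conditionally Gaussian, as in \cite{WHL25}, except that the conditioning variables are optimized too. For networks this simplification is not available. A single influential neuron in a deep layer applies a nonlinearity to a variable with order $n$ parameters.

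\paragraph{Geometry of the landscape.} Theorem~\ref{thm:main} can be applied to tuples $(f_{\theta^1},\dots,f_{\theta^s})$ with constraints on their mutual distances. The best average training error of any such configuration is therefore universal as well.

\paragraph{The formula.} The limit in Theorem~\ref{thm:scm} depends neither on $\gamma$ nor on the linear part of $\sigma$. Condition \eqref{eq:R} plays the role of the de Almeida--Thouless condition. For $\sigma(t)=\operatorname{erf}(t/\sqrt2)$ we have $\kappa(t)=\frac2\pi(\arcsin\frac t2-\frac t2)$. At $\Delta=0.01$ and $\alpha=5$, numerical minimization of $\cL$ gives $q_*\approx0.97$, and the left side of \eqref{eq:R} is about $0.36$. The training error is about $0.0080$ and the excess test error about $0.0027$. The classical value $\Delta/\alpha$ for the latter is $0.0020$.

\paragraph{What is not proved.} Unlike \cite{WHL25}, we obtain no rate of convergence, and we assume rather than prove that the predictors are bounded in $L^2$. Our bound on $K$ is not effective. Theorem~\ref{thm:scm} uses odd activations, fixed readout weights and the incoherence constraint in $\cW$. When \eqref{eq:R} fails, the GE model remains valid, but we only obtain the lower bound (a). We expect replica symmetry breaking there.

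\section{Proof outline}\label{sec:outline}

Theorem~\ref{thm:main} is proved in three steps.
\begin{description}
\item[Step 1.] (\emph{Finitely many predictors at a time.}) On a class of size $e^{O(n)}$, the minimum is close to a free energy at a fixed temperature. The effect of one sample on this free energy can be estimated from a bounded number of draws from the Gibbs measure. Only joint laws of boundedly many predictors therefore matter (Proposition~\ref{prop:lind}).
\item[Step 2.] (\emph{Regularity.}) A chaos element that is uncorrelated with all products of lower-degree elements is nearly Gaussian. By induction, every polynomial has an admissible representation of bounded size (Lemma~\ref{lem:reg}).
\item[Step 3.] (\emph{Sorting by size.}) Representations of different sizes need not be compatible, since an index that is regular at one scale may be decomposed at another. Representations of the same size are compatible, by the Peccati--Tudor theorem. We split the class according to size and apply Step~1 to each of the boundedly many parts.
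\end{description}

For Theorem~\ref{thm:scm} we pass to the GE model. Gordon's inequality reduces the lower bound to a problem about one neuron. For the upper bound, we start from $q_*W^*$ and add nearly orthogonal increments. Each increment follows the part of the gradient that has not yet been revealed. Condition \eqref{eq:R} ensures that the increments reach the unit sphere.

\appendix

\section{Preliminaries}

We use Gaussian concentration, the Gaussian Poincar\'e inequality and the Sudakov--Fernique inequality \cite{Ver18,NP12}, together with the following results.

\begin{itemize}
\item[(P1)] \emph{Hypercontractivity} \cite[Theorem 5.10]{Jan97}. A polynomial $f$ of degree at most $D$ satisfies $\|f\|_{L^s}\le(s-1)^{D/2}\|f\|$ for $s\ge2$.

\item[(P2)] \emph{Products and kurtosis} \cite[Chapters 2 and 5]{NP12}. Every $f\in\cH_D$ equals $I_D(T)$ for a symmetric tensor $T$, with $\|f\|^2=D!\,\|T\|_F^2$. For $1\le j<D$,
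\[
\E[f\,I_j(S)\,I_{D-j}(S')]=D!\,\la T,S\otimes S'\ra.
\]
If $T_{(j)}$ is the $d^j\times d^{D-j}$ flattening of $T$, then
\[
0\le\E f^4-3\|f\|^4\le C_D\max_{1\le j<D}\|T_{(j)}T_{(j)}^\top\|_F^2.
\]

\item[(P3)] \emph{Peccati--Tudor} \cite[Theorems 5.2.7 and 6.2.3]{NP12}. Consider a sequence of vectors of indices, with fixed length and fixed degrees. If the covariances converge and every fourth moment tends to $3$, then the vectors converge in law to a Gaussian vector.

\item[(P4)] \emph{Second-order Poincar\'e inequality} \cite[Theorem 2.2]{Cha09}. If $f\in C^2$ has a finite fourth moment and variance $s^2>0$, then the total variation distance between $f(x)$ and $\mathcal N(\E f,s^2)$ is at most
\[
2\sqrt5\,s^{-2}(\E|\nabla f|^4)^{1/4}(\E\|\nabla^2f\|_{\op}^4)^{1/4}.
\]

\item[(P5)] \emph{Gordon's inequality} \cite[Theorem 3]{TOH15}. Let $\xi,\xi_1,\dots,\xi_n$ be independent copies of the Gaussian process above, and let $\zeta\sim\mathcal N(0,I_n)$ be independent of $\xi$. For a finite set $S$ of centered functions and $c\in\R$,
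\[
\P\Big(\min_{\rho\in S}|(\xi_i(\rho))_{i\le n}|<c\Big)\le2\,\P\Big(\min_{\rho\in S}\{|\zeta|\,\|\rho\|+\xi(\rho)\}\le c\Big).
\]
\end{itemize}

By (P1) and Assumption~\ref{a:stab}, the variables $|v_\theta|^2$ are uniformly integrable over $n$ and $\theta$. By Assumption~\ref{a:loss}, random vectors $v,v'$ that are bounded in $L^2$ satisfy
\begin{equation}\label{eq:lip}
\E|\ell(v)-\ell(v')|\le C\|v-v'\|,
\end{equation}
and likewise for $\ell_{\rm test}$. We write $\mathsf W_2$ for the quadratic Wasserstein distance.

\begin{lemma}[Discretization]\label{lem:disc}
Under Assumptions~\ref{a:loss}--\ref{a:ent}, there is $C$, independent of $r$ and of $\delta\le1$, such that with probability at least $1-\delta-o(1)$,
\[
\Big|\hR^*-\inf_\theta\{\hR(\pi_\delta(\theta))+r(\theta)\}\Big|\le C\delta.
\]
\end{lemma}

\begin{proof}
Subtract a constant from $r$ so that $\inf r=0$, and pick $\theta_0$ with $r(\theta_0)\le1$. By the weak law for uniformly integrable arrays, $\hR(\theta_0)\le C$ with probability tending to one. Outside the exceptional event of Assumption~\ref{a:ent},
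\[
|\hR(\theta)^{1/\pp}-\hR(\pi_\delta(\theta))^{1/\pp}|\le\Lambda\delta\quad\text{for all }\theta.
\]
Both infima can then be restricted to those $\theta$ for which the two risks are bounded by a constant. For such $\theta$ the risks differ by at most $C\delta$.
\end{proof}

\section{Regular representations}

The \emph{weighted degree} of a polynomial in indices is its degree when each index is counted with its own degree.

\begin{lemma}[Regularity]\label{lem:reg}
Fix $k,D,A,\eta>0$ and $\omega:\mathbb N\to(0,\infty)$. There is $K_0$ such that, for every $d$, every polynomial map $v:\R^d\to\R^k$ of degree at most $D$ with $\|v\|\le A$ has an $(\eta,\omega)$-admissible representation of size at most $K_0$ and weighted degree at most $D$.
\end{lemma}

\begin{proof}
Suppose not. For each $N$, let $v_N$, on $\R^{d_N}$, be a counterexample to the choice $K_0=N$. Fix a non-principal ultrafilter, and take all limits along it. Let $\mathbf H_j$ be the Hilbert space of bounded sequences $(f_N)$ with $f_N\in\cH_j$, under the norm $\lim\|f_N\|$, modulo null sequences. Put $\mathbf H_{\le j}=\bigoplus_{i\le j}\mathbf H_i$. By (P1), multiplication is a continuous bilinear map $\mathbf H_{\le i}\times\mathbf H_{\le j}\to\mathbf H_{\le i+j}$.

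Call a unit vector $g\in\mathbf H_j$, $j\ge1$, \emph{regular} if $\lim\E g_N^4=3$. Let $\mathbf P_j\subseteq\mathbf H_{\le j}$ be the closure of the polynomials in regular vectors of weighted degree at most $j$. We claim that $\mathbf P_j=\mathbf H_{\le j}$.

This is clear for $j=0$. Assume it below $j$, and let $f\in\mathbf H_{\le j}$ be orthogonal to $\mathbf P_j$. Since $\mathbf H_{\le j-1}\subseteq\mathbf P_j$, we have $f\in\mathbf H_j$, say $f_N=I_j(T_N)$. For $1\le i<j$, the induction hypothesis and the continuity of multiplication show that $\mathbf P_j$ contains every product of an element of $\mathbf H_i$ and an element of $\mathbf H_{j-i}$. By (P2),
\[
\lim\la T_N,S_N\otimes S_N'\ra=0
\]
for all bounded sequences of symmetric tensors of orders $i$ and $j-i$. The top singular vectors of $(T_N)_{(i)}$ can be taken symmetric, so $\lim\|(T_N)_{(i)}\|_{\op}=0$. Since $\|MM^\top\|_F\le\|M\|_{\op}\|M\|_F$, (P2) gives $\lim\E f_N^4=3\|f\|^4$. Thus $f$ is zero or a multiple of a regular vector. In both cases $f\in\mathbf P_j$, so $f=0$. This proves the claim.

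Applying the claim to the coordinates of $(v_N)$, we find a fixed polynomial map $\Phi$ of weighted degree at most $D$ and finitely many regular vectors $g_i$ with
\[
\lim\|v_N-\Phi(g_{1,N},g_{2,N},\dots)\|<\eta.
\]
We may assume $\|g_{i,N}\|=1$. Let $K$ bound the number of indices, all degrees and all coefficients, and pad the list with linear indices. For a set of $N$ in the ultrafilter, this is an $(\eta,\omega)$-admissible representation of $v_N$ of size $K$. Some such $N$ exceeds $K$, a contradiction.
\end{proof}

\begin{lemma}[Joint laws]\label{lem:clt}
For all $K,N$ and $\eta>0$ there is $t>0$ with the following property. For any $N$ representations $(\Phi^a,g^a)$ of size $K$, with values in $\R^k$ and $t$-regular indices,
\[
\mathsf W_2\Big(\big(\Phi^a(g^a(x))\big)_{a\le N},\ \big(\Phi^a(\xi(g^a))\big)_{a\le N}\Big)\le\eta.
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $t\to0$. Along a subsequence, the degrees are constant, and the coefficients and the covariance matrix of the $NK$ indices converge. By (P3), the vector of indices converges in law to the same Gaussian vector as its image under $\xi$. All moments are bounded by (P1). Hence both vectors in the display converge in $\mathsf W_2$ to the same limit.
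\end{proof}

\section{Lindeberg swapping and proofs of universality}

\begin{proposition}[Comparison]\label{prop:lind}
For each $n$, let $(v_\theta)_{\theta\in S}$ and $(\tilde v_\theta)_{\theta\in S}$ be families of random vectors in $\R^k$, with $|S|\le e^{C_0n}$. Suppose that $|v_\theta|^2$ and $|\tilde v_\theta|^2$ are uniformly integrable over $n$ and $\theta$, and that Assumption~\ref{a:loss} holds.

For every $\eps>0$ there are $N$ and $\eta_0\in(0,1)$, depending only on $\eps,C_0,\Lambda,\pp$ and the uniform integrability of the \emph{first} family, with the following property. If
\begin{equation}\label{eq:tuples}
\sup_{\theta_1,\dots,\theta_N\in S}\mathsf W_2\big((v_{\theta_a})_{a\le N},(\tilde v_{\theta_a})_{a\le N}\big)\le\eta_0
\end{equation}
for all large $n$, then for any penalties the two penalized minima, each computed from $n$ independent samples, differ by at most $\eps$ with probability tending to one.
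\end{proposition}

\begin{proof}
Let $\beta=1+4C_0/\eps$, and define
\[
F=-\frac1{\beta n}\log\sum_{\theta\in S}\exp\Big(-\beta\sum_{i=1}^n\ell(v_{\theta,i})-\beta n\,r(\theta)\Big).
\]
Define $\tilde F$ in the same way. Each is within $\eps/4$ of the corresponding minimum.

For a probability measure $\mu$ on $S$, put
\[
I(\mu)=-\frac1\beta\log\int e^{-\beta\ell(v_\theta)}\,d\mu(\theta),
\]
and define $\tilde I(\mu)$ likewise. Adding a sample to a data set increases $nF$ by $I(\mu)$, where $\mu$ is the Gibbs measure of the other samples and is independent of the new one. By Jensen's inequality, $0\le I(\mu)\le\int\ell(v_\theta)\,d\mu$. Hence
\begin{equation}\label{eq:tail}
\E(I(\mu)-M)_+\le\tau(M):=\sup_{n,\theta}\E(\ell(v_\theta)-M)_+,
\end{equation}
and $\tau(M)\to0$ as $M\to\infty$.

\paragraph{Step 1: Concentration.} Let $I_i$ be the increment caused by sample $i$, and reveal the samples in order, with filtration $\mathcal F_i$. The martingale differences of $nF$ are $\E[I_i\mid\mathcal F_i]-\E[I_i\mid\mathcal F_{i-1}]$. Splitting $I_i=(I_i\wedge M)+(I_i-M)_+$ gives
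\[
\E|F-\E F|\le M/\sqrt n+2\tau(M)\quad\text{for every }M.
\]
So $F-\E F\to0$ in $L^1$. The same argument applies to $\tilde F$.

\paragraph{Step 2: One swap.} Replacing the samples one at a time gives
\[
|\E F-\E\tilde F|\le\sup_\mu|\E I(\mu)-\E\tilde I(\mu)|.
\]
Fix $\mu$ and write $A=\int e^{-\beta\ell(v_\theta)}d\mu$. Then $I(\mu)\wedge M=\psi(A)$, where $\psi(a)=M\wedge(-\beta^{-1}\log a)$ is $e^{\beta M}/\beta$-Lipschitz.

Draw $\theta_1,\dots,\theta_N$ independently from $\mu$, and let $A_N=N^{-1}\sum_ae^{-\beta\ell(v_{\theta_a})}$. Then $\E|A-A_N|\le N^{-1/2}$, and the same holds in the second model. The function $e^{-\beta\ell}$ is $2\Lambda\beta$-Lipschitz. So, given the $\theta_a$, \eqref{eq:tuples} provides a coupling with $\E|A_N-\tilde A_N|\le2\Lambda\beta\eta_0$. By \eqref{eq:lip} and \eqref{eq:tuples}, the bound \eqref{eq:tail} holds for $\tilde I$ with $\tau(M)+C\eta_0$ on the right. Altogether,
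\[
|\E I(\mu)-\E\tilde I(\mu)|\le2\tau(M)+C\eta_0+\frac{e^{\beta M}}\beta\Big(\frac2{\sqrt N}+2\Lambda\beta\eta_0\Big).
\]
Choose $M$, and then $N$ and $\eta_0$, so that this is at most $\eps/4$. With Step~1, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C\ge1$ dominate the constants in \eqref{eq:lip} and Lemma~\ref{lem:disc}, and set $\delta=\eps/(4C)$. Take $N$ and $\eta_0$ from Proposition~\ref{prop:lind}, with accuracy $\eps/2$ and $C_0=C_\delta$. We may assume $\eta_0\le\delta$. Put $\eta=\eta_0/(2\sqrt N)$. Let $\omega(K)$ be the number $t$ given by Lemma~\ref{lem:clt} for $(K,N,\eta_0/2)$, decreased so that $\omega$ is non-increasing.

\paragraph{Existence.} Choose $D$ with $\|P_{>D}v_\theta\|\le\eta/4$ for all $n$ and $\theta$. Apply Lemma~\ref{lem:reg}, with accuracy $\eta/4$, to the truncations at degree $D$. For every function $\omega'$ we obtain $K_0(\omega')$ such that $y$ and each $f_\theta$ have $(\eta/2,\omega')$-admissible representations of size at most $K_0(\omega')$. Define
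\[
\omega_J(K')=\omega(J+K'),\qquad K_J=K_0(\omega_J),\qquad\omega_*(J)=\omega(J+K_J).
\]
Represent $y$ using $\omega_*$, and let $J\le K_0(\omega_*)$ be the size. Then represent each $f_\theta$ using $\omega_J$, with some size $K'\le K_J$. The concatenation represents $v_\theta$ to accuracy $\eta$. It has size $J+K'$, and all its indices are $\omega(J+K')$-regular. Its label component does not depend on $\theta$. This proves (i), with $K=\max_{J\le K_0(\omega_*)}(J+K_J)$.

\paragraph{Equivalence.} Take any admissible model of bounded size, and let $S_{K'}=\{\theta\in\pi_\delta(\Theta):K_\theta=K'\}$. For $N$ elements of $S_{K'}$, replacing each $v_\theta$ by its representation costs at most $\sqrt N\eta=\eta_0/2$ in $\mathsf W_2$. Passing to the lifts costs at most another $\eta_0/2$, by Lemma~\ref{lem:clt}. So \eqref{eq:tuples} holds on $S_{K'}$. The lifts have bounded moments of every order.

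Apply Proposition~\ref{prop:lind} on each $S_{K'}$, with the penalty $\theta'\mapsto\inf\{r(\theta):\pi_\delta(\theta)=\theta'\}$. We discard the sets that are empty or on which this penalty is identically infinite. There are boundedly many sets, so with probability tending to one,
\[
\Big|\inf_\theta\{\hR(\pi_\delta(\theta))+r(\theta)\}-\hR^{*,\sM}\Big|\le\eps/2.
\]
Lemma~\ref{lem:disc} now gives the first claim of (ii). Finally, $\mathsf W_2(v_\theta,v_\theta^{\sM})\le\delta+\eta_0$, so the test errors differ by at most $\eps/2$ by \eqref{eq:lip}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
Let $r'=r$ on $\{\theta:\cR^{\sM}(\theta)\notin I\}$ and $r'=\infty$ elsewhere. Suppose $r'\not\equiv\infty$, and apply the theorem to both $r$ and $r'$. With probability at least $1-2\eps-o(1)$,
\[
\inf(\hR+r')\ge\inf(\hR^{\sM}+r')-\eps\ge\hR^{*,\sM}+2\eps\ge\hR^*+\eps.
\]
This also holds trivially if $r'\equiv\infty$. So every $\theta$ with objective below $\hR^*+\eps$ has $\cR^{\sM}(\theta)\in I$, and the bound on test errors finishes the proof.
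\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
The networks are uniformly Lipschitz with bounded means, and the class has at most $e^{Bn}$ elements. This gives (a).

For (b), let $h^l=W_lx^{l-1}+b_l$ and $u^l=\partial f_\theta/\partial x^l$. By the chain rule,
\[
\nabla^2f_\theta=\sum_{l=1}^L(\nabla h^l)^\top\operatorname{diag}\big(u^l_j\,\sigma''(h^l_j)\big)\,\nabla h^l.
\]
The Jacobians $\nabla h^l$ are bounded in operator norm. Hence $\E\|\nabla^2f_\theta\|_{\op}^4\le C\sum_{l,j}\E(u_j^l)^4\to0$, uniformly in $\theta$.

Fix $N$, and take any sequence of $N$-tuples of parameters along which the means and covariances of $(v_{\theta_a})_a$ converge. Every fixed linear combination of the coordinates has bounded gradient and vanishing Hessian. By (P4), it converges in law to the Gaussian with the limiting mean and variance; this is trivial if that variance is zero. The Cram\'er--Wold device and Gaussian concentration give joint convergence in $\mathsf W_2$. Therefore the left side of \eqref{eq:tuples}, with $\tilde v_\theta=\xi(v_\theta)$, tends to zero for every $N$. Proposition~\ref{prop:lind} and \eqref{eq:lip} conclude the proof.
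\end{proof}

\section{The soft committee machine}

We write $\av_j$ for $\frac1m\sum_{j\le m}$, and ``whp'' for ``with probability tending to one''.

\subsection{Notation and discretization}

Since $\sigma''$ is bounded, $\sum_jj^2\mu_j^2<\infty$. So $\kappa$ is odd and $C^2$ on $[-1,1]$, and
\begin{equation}\label{eq:kappa}
|\kappa(t)|\le\kappa(1)|t|^3,\qquad|\kappa'(t)|\le\kappa'(1)t^2,\qquad|\kappa''(t)|\le\kappa''(1)|t|.
\end{equation}
Identify $\cH_j$ isometrically with the symmetric $j$-tensors, so that $\He_j(\la w,\cdot\ra)$ corresponds to $w^{\otimes j}$ when $|w|=1$. For $|w|\le1$, let $\phi(w)=(\mu_jw^{\otimes j})_{j\ge3}$. Then $\la\phi(w),\phi(w')\ra=\kappa(\la w,w'\ra)$.

For a matrix $M$ with rows $M_j$ in the unit ball, put
\[
\overline M=\frac1{\sqrt m}\sum_jM_j,\qquad T(M)=\frac1{\sqrt m}\sum_j\phi(M_j),\qquad\vartheta(M)=T(M)-T(W^*)-\sqrt\Delta\,z.
\]
For $W\in\cW$, the residual has the orthogonal decomposition
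\[
\rho_W:=f_W-y=\mu_1(\overline W-\overline{W^*})+\vartheta(W).
\]
Thus $\|\rho_W\|^2=\Delta+\cE(W)$ and $\hR^{\sG}(W)=\frac1n\sum_i\xi_i(\rho_W)^2$.

Suppose that $M,M'$ have bounded operator norms and that $R=MM'^\top$ has uniformly small off-diagonal entries. Then $\|R\|_F^2=O(m)$, and \eqref{eq:kappa} gives
\begin{equation}\label{eq:diag}
\la T(M),T(M')\ra=\av_j\kappa(R_{jj})+o(1).
\end{equation}

Every subset of $\cW$ contains a $\delta$-net of itself, in operator norm, with at most $(1+2B/\delta)^{md}$ points. Theorem~\ref{thm:deep}(b) applies to any such net, because all readout weights equal $m^{-1/2}$.

\begin{lemma}\label{lem:net}
For $W,W'\in\cW$ we have $\|f_W-f_{W'}\|\le C\|W-W'\|_{\op}$. For every $\delta\in(0,1/2)$, whp,
\[
\sup_{\|W-W'\|_{\op}\le\delta}\ \frac1n\sum_i(f_W-f_{W'})(x_i)^2\le C\delta^2\log(1/\delta).
\]
\end{lemma}

\begin{proof}
Differentiating,
\[
|\nabla(f_W-f_{W'})(x)|\le C\|W-W'\|_{\op}(1+|x|/\sqrt m).
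\]
The function $f_W-f_{W'}$ is odd, so the Poincar\'e inequality gives the first claim.

Let $\bar x$ be the projection of $x$ onto the ball of radius $2\sqrt d$. Whp, $\bar x_i=x_i$ for all $i$. The function $x\mapsto(f_W-f_{W'})(\bar x)$ is odd and $C\|W-W'\|_{\op}$-Lipschitz, and hence centered and sub-Gaussian with that constant.

Take nets of $\cW$ at the scales $2^{-s}$, $s\ge1$. There are at most $e^{Csn}$ pairs of points in the nets at scales $s$ and $s+1$. By a union bound, whp, for all $s$ and all such pairs at distance at most $6\cdot2^{-s}$, the vector of differences at the $\bar x_i$ has norm at most $C2^{-s}\sqrt{sn}$. Summing along chains that start at scale $2^{-s}\asymp\delta$ gives the second claim.
\end{proof}

\subsection{Lower bound}

Let $\tau=d^{-1/10}$. For a unit vector $w$, let
\[
\mathcal I(w)=\{l:|\la w,w_l^*\ra|>\tau\}.
\]
This set has at most $B^2d^{1/5}$ elements, so the corresponding teacher neurons have Gram matrix $I+o(1)$ in operator norm. Let $Q(w)$ be the norm of the projection of $w$ onto their span. Let $\bar q(w)=\max(0,\max_l\la w,w_l^*\ra)$, so that $\bar q(w)\le\max(Q(w),\tau)$.

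The function $\bar\kappa(t)=\kappa(t)/t^2$, with $\bar\kappa(0)=0$, is continuous and strictly increasing on $[0,1]$. Split the sum below according to $\mathcal I(w)$, and drop its negative terms. By \eqref{eq:kappa}, uniformly in $w$,
\[
\sum_l\kappa(\la w,w_l^*\ra)\le Q(w)^2\,\bar\kappa(\bar q(w))+o(1)\le\kappa(Q(w))+o(1).
\]
By \eqref{eq:diag}, $\|T(W)\|^2=\kappa(1)+o(1)$ on $\cW$. Write $Q_j=Q(w_j)$ and $\bar q_j=\bar q(w_j)$. Uniformly on $\cW$, we obtain
\begin{equation}\label{eq:energy}
\Delta+\cE(W)\ge\Delta+2\kappa(1)-2\av_jQ_j^2\,\bar\kappa(\bar q_j)-o(1)\ge\av_jU(Q_j)-o(1).
\end{equation}
Define
\[
\Gamma(W)=\sqrt{\Delta+\cE(W)}-\sqrt{\kappa'(1)/\alpha}\;\av_j\sqrt{1-Q_j^2}.
\]

\begin{lemma}\label{lem:lower}
For every deterministic sequence of nonempty sets $\cW'\subseteq\cW$,
\[
\inf_{\cW'}\hR^{1/2}\ge\inf_{\cW'}\Gamma-o_\P(1).
\]
\end{lemma}

\begin{proof}
Let $H(w)=-\xi(\phi(w))$ on the unit sphere. Since $1-t^j\le j(1-t)$ on $[-1,1]$,
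\[
\E(H(w)-H(w'))^2\le\kappa'(1)|w-w'|^2.
\]
Let $P_E$ be the projection onto a subspace $E$. The Sudakov--Fernique inequality gives
\[
\E\sup_{|P_Ew|\ge q}H(w)\le\sqrt{\kappa'(1)}\Big(\sqrt{(1-q^2)d}+\sqrt{\dim E}\Big).
\]
There are $e^{O(d^{1/5}\log d)}$ possible sets $\mathcal I(w)$. Apply Gaussian concentration, with deviation $d^{1/4}$, to their spans and to all $q\in\{0,1/d,\dots,1\}$. Whp, for all unit $w$,
\[
H(w)\le\sqrt{d\,\kappa'(1)(1-Q(w)^2)}+o(\sqrt d).
\]
The remaining terms of $\xi(\rho_W)$ are $O_\P(\sqrt d)=o_\P(\sqrt n)$, uniformly on $\cW$. Also $|\zeta|=\sqrt n+O_\P(1)$, and $\|\rho_W\|$ is bounded. Hence, uniformly on $\cW$,
\[
|\zeta|\,\|\rho_W\|+\xi(\rho_W)\ge\sqrt n\,\big(\Gamma(W)-o_\P(1)\big).
\]
By (P5), the claim holds for $\hR^{\sG}$ on any $\delta$-net of $\cW'$. Theorem~\ref{thm:deep}(b) transfers it to $\hR$ on that net. Apply Lemma~\ref{lem:net} and let $\delta\to0$.
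\end{proof}

\subsection{Upper bound}

We first record a way of revealing a Gaussian process along adaptively chosen directions that are only approximately orthonormal. Recall that an \emph{isonormal process} on a Hilbert space $\cK$ is a centered Gaussian process $\sG$ with $\E\,\sG(v)\sG(v')=\la v,v'\ra$. For $O:\R^n\to\cK$, write $O^*\sG=(\sG(Oe_i))_{i\le n}$.

\begin{lemma}[Adaptive queries]\label{lem:query}
Let $\cK$ be an infinite-dimensional separable Hilbert space, and fix $p$. Let $X_1,\dots,X_p$ be independent standard Gaussian vectors in Euclidean spaces $E_t$ of dimension $O(n)$. Let $\sQ_t:E_t\to\cK$ be a linear map that depends measurably on $X_1,\dots,X_{t-1}$. Suppose that
\[
\|\sQ_t\|_{\op}=O_\P(1),\qquad\|\sQ_s^*\sQ_t-\mathbf 1_{s=t}I\|_{\HS}=o_\P(\sqrt n).
\]
Then there is an isonormal process $\sG$ on $\cK$ with the following property. Let $O:\R^n\to\cK$ be selected from a finite deterministic family of uniformly bounded operators, as a function of the $X_t$ and of independent auxiliary randomness. For any uniformly bounded operators $Y_t:\R^n\to E_t$,
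\[
\Big|O^*\sG-\sum_tO^*\sQ_tX_t\Big|\le\Big\|O-\sum_t\sQ_tY_t\Big\|_{\HS}+o_\P(\sqrt n).
\]
\end{lemma}

\begin{proof}
Put $P_0=0$ and $\sQ_t'=(I-P_{t-1})\sQ_t$. Write $\sQ_t'=V_t|\sQ_t'|$, where $V_t$ is an isometry into $\ker P_{t-1}$, and set $P_t=P_{t-1}+V_tV_t^*$.

We show by induction that $\|V_t-\sQ_t\|_{\HS}=o_\P(\sqrt n)$. For $s<t$,
\[
\|V_s^*\sQ_t\|_{\HS}\le\|\sQ_s^*\sQ_t\|_{\HS}+\|V_s-\sQ_s\|_{\HS}\|\sQ_t\|_{\op}=o_\P(\sqrt n).
\]
Hence $\|\sQ_t'-\sQ_t\|_{\HS}=o_\P(\sqrt n)$. Moreover,
\[
\|V_t-\sQ_t'\|_{\HS}=\|I-|\sQ_t'|\|_{\HS}\le\|I-\sQ_t'^*\sQ_t'\|_{\HS}=o_\P(\sqrt n).
\]

Let $\sG'$ be an independent isonormal process, and define
\[
\sG(v)=\sum_t\la V_tX_t,v\ra+\sG'((I-P_p)v).
\]
Integrating out $\sG',X_p,\dots,X_1$ in this order gives $\E e^{i\sG(v)}=e^{-\|v\|^2/2}$. As $\sG$ is linear, it is isonormal.

Since $V_t-\sQ_t$ is independent of $X_t$, we have $\|(V_t-\sQ_t)X_t\|=o_\P(\sqrt n)$. The contribution of $\sG'$ to $O^*\sG$ is conditionally Gaussian with covariance $O^*(I-P_p)O$. Its norm is therefore at most $\|(I-P_p)O\|_{\HS}+O_\P(1)$. Finally,
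\[
\|(I-P_p)O\|_{\HS}\le\Big\|O-\sum_tV_tY_t\Big\|_{\HS}\le\Big\|O-\sum_t\sQ_tY_t\Big\|_{\HS}+o_\P(\sqrt n).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
If $q\in(0,1)$ satisfies \eqref{eq:R} in place of $q_*$, then $\min_\cW\hR^{1/2}\le|\cL(q)|+o_\P(1)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Step sizes.} For $c\in[q^2,1]$, define
\[
V(c)=\Delta+\kappa(1)-2\kappa(q)+\kappa(c),\qquad\lambda^2=\frac{1-q^2}{V(1)\kappa'(1)},\qquad\Psi(c)=q^2+\lambda^2V(c)\kappa'(c),
\]
with $\lambda>0$. Note that $V(1)=U(q)$. The map $\Psi$ is increasing and strictly convex, and $\Psi(1)=1$. Condition \eqref{eq:R} says exactly that $\Psi'(1)\le1$. So the sequence $c_0=q^2$, $c_{t+1}=\Psi(c_t)$ increases strictly to $1$.

By convention, all terms with index $-1$ are zero. Define $a_t,b_t>0$ by
\[
b_t^2=V(c_t)-V(c_{t-1}),\qquad a_t^2=c_{t+1}-c_t=\lambda^2\big(V(c_t)\kappa'(c_t)-V(c_{t-1})\kappa'(c_{t-1})\big).
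\]

\smallskip\noindent\emph{Step 2: The candidate.} Fix $J\ge1$. Let $\zeta_t\in\R^n$ and $Z_t\in\R^{m\times d}$, $0\le t\le J$, be independent and standard Gaussian. Set
\[
M_0=qW^*,\qquad M_{t+1}=M_t-\frac{a_t}{\sqrt d}Z_t,\qquad u_t=\frac1{\sqrt n}\sum_{s\le t}b_s\zeta_s,\qquad\widetilde W=M_J+\sqrt{\frac{1-c_J}d}\,Z_J.
\]
Let $\Pi=\mathbf 1\mathbf 1^\top/m$, and let $W$ be obtained by normalizing the rows of $\widetilde W+\Pi(W^*-\widetilde W)$.

Whp, $\|\widetilde W\|_{\op}\le B_*+1+\sqrt\gamma+o(1)$, and each row of $W$ is within $O(\sqrt{\log d/d})$ of the corresponding row of $\widetilde W$. It follows that, whp, $W\in\cW$ and $|\overline W-\overline{W^*}|=o(1)$.

Whp, all the matrices $M_t,W,W^*,Z_t/\sqrt d$ have bounded operator norms, and the rows of $M_t$ lie in the open unit ball. Inner products between rows with different indices are uniformly $o(1)$. Uniformly in $j$, for $s\le J$ and $t<J$,
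\begin{equation}\label{eq:rows}
\begin{gathered}
\la M_{s,j},M_{s',j}\ra\to c_{s\wedge s'}\ \ (s'\le J),\qquad\la M_{s,j},w_j\ra\to c_s,\qquad\la M_{s,j},w_j^*\ra\to q,\qquad\la w_j,w_j^*\ra\to q,\\
\la w_j,Z_{t,j}\ra/\sqrt d\to-a_t,\qquad\la w_j^*,Z_{t,j}\ra/\sqrt d\to0.
\end{gathered}
\end{equation}
Let $\vartheta_t=\vartheta(M_t)$. By \eqref{eq:diag}, in probability,
\begin{equation}\label{eq:gram}
\la\vartheta_s,\vartheta_t\ra\to V(c_{s\wedge t}),\qquad\la\rho_W,\vartheta_t\ra\to V(c_t),\qquad\|\rho_W-\vartheta_J\|^2\to V(1)-V(c_J).
\end{equation}
Also $\la u_s,u_t\ra\to V(c_{s\wedge t})$.

\smallskip\noindent\emph{Step 3: The queries.} Let $D_t$ be $\sqrt m$ times the differential of $T$ at $M_t$. With $R=M_sM_t^\top$,
\[
\la D_sX,D_tX'\ra=\sum_{j,l}\kappa'(R_{jl})\la X_j,X_l'\ra+\sum_{j,l}\kappa''(R_{jl})\la X_j,M_{t,l}\ra\la M_{s,j},X_l'\ra.
\]
By \eqref{eq:kappa}, the matrix $(\kappa'(R_{jl}))$ has bounded absolute row and column sums. The second sum is at most $\kappa''(1)\|XM_t^\top\|_F\|M_sX'^\top\|_F$. So $\|D_t\|_{\op}$ is bounded whp. Using \eqref{eq:kappa} again,
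\[
\|D_s^*D_t-\kappa'(c_{s\wedge t})I\|_{\HS}^2\le2d\sum_j\big(\kappa'(R_{jj})-\kappa'(c_{s\wedge t})\big)^2+Cd\sum_{j\ne l}R_{jl}^4+C\|R\|_F^2=o_\P(n).
\]
Let $\cK$ be the tensor product of $\R^n$ with the centered functions in $L^2$. Define $A_t:\R^n\to\cK$ and $C_t:\R^{m\times d}\to\cK$ by
\[
A_tu=\frac1{b_t}\,u\otimes(\vartheta_t-\vartheta_{t-1}),\qquad C_tX=\frac\lambda{a_t}\big(u_t\otimes D_tX-u_{t-1}\otimes D_{t-1}X\big).
\]
We set a query to zero if a row of some matrix that it uses is outside the open unit ball. Order the queries as $A_0,C_0,A_1,\dots,C_{J-1},A_J$, with answers $\zeta_0,Z_0,\zeta_1,\dots,Z_{J-1},\zeta_J$. Each query depends only on earlier answers.

By \eqref{eq:gram} and the last estimate, $A_s^*A_t$ and $C_s^*C_t$ equal $\mathbf 1_{s=t}I$ up to $o_\P(\sqrt n)$ in Hilbert--Schmidt norm. Each $A_s^*C_t$ is bounded and has rank at most two. So Lemma~\ref{lem:query} applies, with $Z_J$ as auxiliary randomness. We realize the GE model as $\xi_i(\rho)=\sG(e_i\otimes\rho)$.

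\smallskip\noindent\emph{Step 4: The residuals.} Let $Ou=u\otimes\rho_W$. By \eqref{eq:gram},
\[
\sum_{t\le J}O^*A_t\zeta_t=\sqrt n\,u_J+o_\P(\sqrt n).
\]
Next,
\[
\la T(W),D_sZ_t\ra=\frac1{\sqrt m}\sum_{j,l}\kappa'(\la w_l,M_{s,j}\ra)\,\la w_l,Z_{t,j}\ra.
\]
The terms with $j\ne l$ contribute $o_\P(\sqrt{md})$, since the $|\kappa'|$ factors sum to $O(m)$. The same expansion holds with $W^*$ in place of $W$. By \eqref{eq:rows},
\[
\la\rho_W,D_sZ_t\ra=-a_t\,\kappa'(c_s)\sqrt{md}+o_\P(\sqrt n).
\]
The contributions of the $C_t$ therefore telescope:
\[
\sum_{t<J}O^*C_tZ_t=-\lambda\sqrt{md}\;\kappa'(c_{J-1})\,u_{J-1}+o_\P(\sqrt n).
\]
Finally, $\sum_tb_tA_tu=u\otimes\vartheta_J$, so $\|O-\sum_tb_tA_t\|_{\HS}=\sqrt n\,\|\rho_W-\vartheta_J\|$.

Fix a $\delta$-net $S$ of $\cW$, and let $W^\circ\in S$ be nearest to $W$. By Lemma~\ref{lem:net}, $\|\rho_{W^\circ}-\rho_W\|\le C\delta$ whp. Replacing $W$ by $W^\circ$ thus changes the three quantities above by at most $C_J\delta\sqrt n$ whp. Lemma~\ref{lem:query} gives
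\[
\hR^{\sG}(W^\circ)^{1/2}\le\Big|u_J-\frac{\lambda\kappa'(c_{J-1})}{\sqrt\alpha}\,u_{J-1}\Big|+\sqrt{V(1)-V(c_J)}+C_J\delta+o_\P(1).
\]
By Theorem~\ref{thm:deep}(b), the same bound holds for $\min_S\hR^{1/2}$. Let $n\to\infty$, then $\delta\to0$, then $J\to\infty$. The right side tends to
\[
\sqrt{V(1)}\;\big|1-\lambda\kappa'(1)/\sqrt\alpha\big|=|\cL(q)|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scm}}

\paragraph{Part (a).} By \eqref{eq:energy} and the concavity of the square root,
\begin{equation}\label{eq:gamma}
\Gamma(W)\ge\av_j\cL(Q_j)-o(1)\ge\cL(q_*)-o(1)
\end{equation}
uniformly on $\cW$. Apply Lemma~\ref{lem:lower} with $\cW'=\cW$.

\paragraph{Part (b).} Since $\cL'(q)\to+\infty$ as $q\to1$, we have $q_*<1$. Since $\kappa''(1)\ge2\kappa'(1)$, condition \eqref{eq:R} gives $q_*^2>1/2$. It also gives $(1-q_*^2)\kappa'(1)\le U(q_*)$, so $\cL(q_*)>0$ because $\alpha>1$. Part (a) and Proposition~\ref{prop:upper} now show that $\min_\cW\hR\to\cL(q_*)^2$.

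Suppose that $q_*$ is the only minimizer, and consider a deterministic sequence $W\in\cW$ with $\Gamma(W)\to\cL(q_*)$. By \eqref{eq:gamma}, $\av_j|Q_j-q_*|\to0$. The definition of $\Gamma$ then gives $\Delta+\cE(W)\to U(q_*)$.

The first inequality in \eqref{eq:energy} now gives $\av_j\bar\kappa(\bar q_j)\ge\bar\kappa(q_*)-o(1)$. Since $\bar q_j\le\max(Q_j,\tau)$ and $\bar\kappa$ is strictly increasing, $\av_j|\bar q_j-q_*|\to0$. Two different rows of $W$ satisfy
\[
\la w_j,w_l^*\ra^2+\la w_{j'},w_l^*\ra^2\le1+d^{-1/3},
\]
whereas $2q_*^2>1$. So the map that sends a neuron to its closest teacher neuron is injective outside a set of $o(m)$ neurons. Hence both limits in part (b) hold along this sequence.

For $\eps>0$, let $\cW_\eps$ be the set of $W\in\cW$ at which one of the two quantities in part (b) is more than $\eps$ away from its claimed limit. The previous argument, applied along subsequences, shows that $\liminf_n\inf_{\cW_\eps}\Gamma>\cL(q_*)$. By Lemma~\ref{lem:lower}, whp $\widehat W\notin\cW_\eps$.

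\paragraph{Part (c).} As $\alpha\to\infty$, $\cL$ converges uniformly to $\sqrt U$, which is minimized only at $1$. So all minimizers tend to $1$, and \eqref{eq:R} follows because $U\ge\Delta$. For uniqueness, put $e=\sqrt{1-q^2}$. The stationarity equation reads
\[
\frac{e\,\kappa'(q)}{q\sqrt{U(q)}}=\sqrt{\kappa'(1)/\alpha}.
\]
Its left side is $C^1$ in $e$, with derivative $\kappa'(1)/\sqrt\Delta>0$ at $e=0$. It is therefore injective on a neighborhood of $e=0$ that does not depend on $\alpha$. \qed

\end{document}
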